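\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\H}{\mathbb H}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Mass Generation for Supersymmetric\\ Hyperbolic $\sigma$-models in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that correlations in the $\H^{2|2N}$ nonlinear $\sigma$-model on $\Z^2$ decay exponentially, at every temperature and for every $N\ge1$. The previous bounds at low temperature were polynomial. As applications, the vertex-reinforced jump process and the edge-reinforced random walk on $\Z^2$ are positive recurrent for all parameters, and connection probabilities in the arboreal gas on $\Z^2$ decay exponentially for all edge weights. We also show that on any finite graph the partition function is a polynomial with nonnegative coefficients, jointly in all couplings and pinnings.
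\end{abstract}

\section{Introduction}

Let $\Lambda\subset\Z^2$ be finite, and let $|x|$ denote the supremum norm. Attach couplings $J_{ij}\ge0$ to the nearest neighbor pairs of $\Lambda$ and pinnings $\eps_i\ge0$ to its sites, so that every connected component of $\{J>0\}$ contains a site with $\eps_i>0$. For $t\in\R^\Lambda$ define the matrix $D=D(t)$ by
\[
D_{ij}=-J_{ij}\quad(i\ne j),\qquad D_{ii}=\sum_jJ_{ij}e^{t_j-t_i}+\eps_ie^{-t_i}.
\]
Given $a>0$, we study the probability measure
\begin{equation}\label{E:mu}
d\mu(t)=\frac1{Z}\,e^{-\sum_{\{i,j\}}J_{ij}(\cosh(t_i-t_j)-1)-\sum_i\eps_i(\cosh t_i-1)}\,(\det D)^a\prod_{i\in\Lambda}\frac{dt_i}{\sqrt{2\pi}} .
\end{equation}
We write $\langle\cdot\rangle$ for its expectation and put $G=D^{-1}$. When $a=N-1/2$ with $N\ge1$ an integer, $\mu$ is the law of the horospherical coordinate $t$ in the $\sigma$-model with target $\H^{2|2N}$, and $\langle G_{xy}\rangle$ is the two-point function of that model \cite{Cr}.

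\subsection{Overview and Motivation}

Two values of $a$ have a second life in probability. The case $a=1/2$ is Zirnbauer's model \cite{Z}. There $\mu$ is the mixing measure of the vertex-reinforced jump process (VRJP) and, if the couplings are Gamma distributed, of the linearly edge-reinforced random walk (ERRW) \cite{ST}. The case $a=3/2$ describes the arboreal gas, the random spanning forest in which a forest $F$ has weight $\prod_{e\in F}J_e$ \cite{CJSSS,BCHS}. Both models have a phase transition in dimensions $d\ge3$ \cite{DS,DSZ,BCH}.

In two dimensions, Polyakov's renormalization argument \cite{Pol} predicts exponential decay at every inverse temperature $\beta$, with a correlation length exponential in $\beta$. For the hyperbolic models this is stated as an open problem in \cite{Cr}; see also the survey \cite{BH}. Exponential decay has been proved for small $\beta$, in \cite{DS} for $N=1$ and in \cite{DDF} for all $N\ge2$, with corresponding results for the reinforced walks in \cite{ST,ACK}. For large $\beta$ the best bounds we know are powers of the distance, with an exponent that vanishes as $\beta\to\infty$. They are due to Sabot \cite{S} and Kozma and Peled \cite{KP} for $N=1$, to Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} for $N=2$, and to Crawford \cite{Cr} for general $N$. Recurrence of the two reinforced walks on $\Z^2$ is known \cite{SZ,S,KP}; see also \cite{BHS}.

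Polyakov's prediction was recently proved for the compact $O(n)$ models with $n\ge3$, by OpenAI \cite{OAI} and by Ding, Huang and Yang \cite{DHY}. These proofs use bounded spins and Ginibre's inequalities, neither of which is available for \eqref{E:mu}.

\subsection{Summary of Results and Discussion}

Our first two theorems hold for $a=1/2$ and for all real $a>1$, and hence for every $\H^{2|2N}$ model. Their constants do not depend on $\Lambda$, on $\eps$, or on the choice of couplings $0\le J_{ij}\le\beta$.

\begin{theorem}[Bounds on Laplace Transforms]\label{T:Laplace}
Let $a=1/2$ or $a>1$, let $\beta<\infty$, and let $0<p<2a$. There are $C,m>0$ such that, if $\eps$ is supported at the site $0$, then
\[
\big\langle e^{p(t_v-t_0)}\big\rangle\le Ce^{-m|v|}\qquad(v\in\Lambda).
\]
\end{theorem}

\begin{theorem}[Bounds on the Green's Function]\label{T:Green}
Let $a=1/2$ or $a>1$, let $\beta<\infty$, and let $0<s<a$. There are $C,m>0$ such that, for every pinning,
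\[
\langle G_{xy}^s\rangle\le Ce^{-m|x-y|}\qquad(x,y\in\Lambda).
\]
In particular this holds with $s=1$ when $a>1$. When $a=1/2$ and $\eps_x,\eps_y>0$, we also have
\[
\langle G_{xy}\rangle\le C(\eps_x\eps_y)^{-1/2}e^{-m|x-y|}.
\]
\end{theorem}

The range of $p$ is optimal, since $\langle e^{2a(t_v-t_0)}\rangle=1$. For $a=1/2$, pinning at $x$ alone gives $\langle G_{xy}\rangle=1/\eps_x$, so the last bound needs both sites to be pinned. The proofs give $1/m\le\exp(C'(1+\beta)^\theta)$, with $C'$ independent of $\beta$ and
\begin{equation}\label{E:theta}
\theta=2\ \text{ if }a=\tfrac12,\qquad\text{any }\theta>\frac{2a-1}{a-1}\ \text{ if }1<a\le2,\qquad\theta=1\ \text{ if }a>2 .
\end{equation}

\begin{corollary}[Forests and Reinforced Walks]\label{C:Prob}
Let $\beta<\infty$.
\begin{enumerate}
\item There are $C,m>0$ such that the arboreal gas on any finite subgraph of $\Z^2$, with edge weights at most $\beta$, connects $x$ to $y$ with probability at most $Ce^{-m|x-y|}$.
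\item The jump chain of the VRJP on $\Z^2$ with weights in $(0,\beta]$, and the ERRW on $\Z^2$ with initial weights in $(0,\beta]$, are mixtures of positive recurrent Markov chains.
\end{enumerate}
\end{corollary}

The polynomial bounds of \cite{Cr} rest on a positivity property of $Z$. For $a=n+1/2$, Crawford showed that $\partial_{J_e}^kZ>0$ if $k\le\lceil n/2\rceil$ or $k=n$. He obtained nonnegativity for the remaining $k\le n$ when $\eps$ is a one-point pinning of size at most $1$, and expected this restriction to be unnecessary. We remove it and also treat all mixed derivatives.

\begin{theorem}[Positivity of All Coefficients]\label{T:Pos}
Let $a=n+1/2$ with $n\ge1$ an integer, and consider \eqref{E:mu} on any finite graph. Then $Z$ is a polynomial in $(J,\eps)$ with nonnegative coefficients. It has degree $n$ in each variable, and $\partial^k_{J_e}Z>0$ for every edge $e$, every $k\le n$ and all $J,\eps\ge0$.
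\end{theorem}

We do not treat the values $a\in(0,1/2)\cup(1/2,1]$, none of which corresponds to an $\H^{2|2N}$ model. We also reach the predicted exponent $\theta=1$ only for $a>2$.

All proofs use the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng \cite{STZ}, extended to general $a$. For $a>1$ the diagonal of its Green's function has bounded mean, and we play this against a logarithmic cutoff. This is the mechanism that makes the spherical and large-$n$ models massive; see \cite{Ku}. For $a=1/2$ that mean is infinite, and we show instead that the effective coupling across a large annulus is small. Two ideas in that argument are borrowed. Integrating out one vertex at a time, in order to compare effective couplings with conductances, is due to Poudevigne \cite{Pou}. Gaining a factor $1/\log L$ on an annulus from a multiscale antisymmetric kernel, whose double gradient has small Hilbert--Schmidt norm, is the idea of \cite{OAI}. The new ingredient, which replaces the rotation identities of \cite{OAI}, is Lemma \ref{L:Step}. The passage from one scale to exponential decay follows the fractional moment method of \cite{ASFH}; fractional moments were applied to this operator at small $\beta$ in \cite{CZ}.

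Section \ref{S:Rep} sets up the representation, and Section \ref{S:Crit} reduces exponential decay to an estimate on one box. Sections \ref{S:Big} and \ref{S:Half} prove that estimate for $a>1$ and $a=1/2$. Section \ref{S:Final} deduces Theorems \ref{T:Laplace} and \ref{T:Green} and Corollary \ref{C:Prob}. Section \ref{S:Pos} proves Theorem \ref{T:Pos} and depends only on Section \ref{S:Rep}.

\section{The Dual Schr\"odinger Representation}\label{S:Rep}

Let $V$ be a finite set, and let $W$ be a symmetric matrix on $V$ with nonnegative entries and zero diagonal. For $h\in\R^V$ put $H=\diag(h)-W$, and define
\[
\CZ(W)=\int_{H>0}(\det H)^{a-1}e^{-\langle\one,H\one\rangle/2}\prod_{i\in V}\frac{dh_i}{\sqrt{2\pi}} .
\]
This is finite for $a>1$ because $\det H\le\prod_i h_i$, and for $a=1/2$ by Lemma \ref{L:Half} below. Let $P_W$ be the corresponding probability measure.

For $U\subset V$, let $G^U$ be the inverse of the principal submatrix $H_U$, extended by zero. Since $H_U>0$ and $W\ge0$, we have the convergent expansion
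\begin{equation}\label{E:paths}
G^U_{ij}=\sum_{i=i_0,i_1,\dots,i_n=j}\frac{W_{i_0i_1}\cdots W_{i_{n-1}i_n}}{h_{i_0}\cdots h_{i_n}}
\end{equation}
over paths in $U$. So $G^U_{ij}$ is nonnegative, increasing in $U$ and decreasing in $h$.

To \emph{eliminate} $U$ means to pass to the Schur complement $H'=\diag(h')-W'$ on $V\setminus U$, whose weights are
\[
W'_{ij}=W_{ij}+(WG^UW)_{ij}\qquad(i\ne j).
\]
Eliminating a set in several stages gives the same result as eliminating it at once.

\begin{lemma}\label{L:Elim}
Let $\eta_i=\sum_{j\notin U}W_{ij}$ for $i\in U$, and put $Q_U=\langle\one,H_U\one\rangle-2\langle\eta,\one\rangle+\langle\eta,G^U\eta\rangle$. Then
\[
\CZ(W)=\int_{H_U>0}(\det H_U)^{a-1}e^{-Q_U/2}\,\CZ(W')\prod_{i\in U}\frac{dh_i}{\sqrt{2\pi}} .
\]
The integrand is proportional to the density of $h_U$. Given $h_U$, the law of $h'$ is $P_{W'}$.
\end{lemma}

\begin{proof}
We have $H>0$ if and only if $H_U>0$ and $H'>0$. Moreover $\det H=\det H_U\det H'$ and $\langle\one,H\one\rangle=Q_U+\langle\one,H'\one\rangle$. For fixed $h_U$, the vector $h'$ is a translate of $h_{V\setminus U}$.
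\end{proof}

Two cases will be used repeatedly. For $U=\{v\}$ and $w=\sum_jW_{vj}$, the lemma reads
\begin{equation}\label{E:one}
\CZ(W)=\int_0^\infty h^{a-1}e^{-(h-w)^2/2h}\,\CZ(W')\frac{dh}{\sqrt{2\pi}},\qquad W'_{ij}=W_{ij}+\frac{W_{iv}W_{vj}}h .
\end{equation}
For $U=V\setminus\{i\}$ it shows that
\begin{equation}\label{E:g}
g_i:=1/G^V_{ii}\ \text{ is independent of }(h_j)_{j\ne i},\text{ with density proportional to }g^{a-1}e^{-g/2}.
\end{equation}
We write $g$ for a generic variable with this law. Note that $\E g^{-s}<\infty$ for $s<a$, and that $G^U_{ij}\le(g_ig_j)^{-1/2}$ for every $U$.

\begin{lemma}\label{L:t}
Let $V=\Lambda\cup\{\dagger\}$, with $W=J$ on $\Lambda$ and $W_{i\dagger}=\eps_i$. Then $D(t)$ under $\mu$ has the law of $H_\Lambda$ under $P_W$, and $e^t=G\eps$. Moreover $Z=\CZ(W)/\CZ_1$, where $\CZ_1$ is the value of $\CZ$ for a single vertex.
\end{lemma}

\begin{proof}
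Put $h_i=D_{ii}(t)$. Then $H_\Lambda e^t=\eps$. Also $H_\Lambda>0$, since $\diag(e^t)H_\Lambda\diag(e^t)$ is a weighted Laplacian with killing in every component. Conversely, if $H_\Lambda>0$ then $G^\Lambda\eps$ has positive entries by \eqref{E:paths}. So $t\mapsto h_\Lambda$ is a bijection onto $\{H_\Lambda>0\}$. Its derivative is $\partial h_i/\partial t_j=-e^{-t_i}H_{ij}e^{t_j}$, so its Jacobian is $\det H_\Lambda$. The exponent in \eqref{E:mu} equals $-Q_\Lambda/2$, and Lemma \ref{L:Elim} finishes the proof.
\end{proof}

For $x\ne y$ define
\[
\phi^U_{xy}=\sum_jW_{xj}G^{U\setminus\{x\}}_{jy},
\]
and put $\phi^U_{xx}=1$. This is the sum over paths from $x$ to $y$ which stay in $U\setminus\{x\}$ after leaving $x$, so it does not depend on $h_x$. If $x\in U$, then $G^U_{xy}=G^U_{xx}\phi^U_{xy}$.

\begin{lemma}\label{L:Moment}
We have $\E(\phi^U_{xy})^{2a}\le1$.
\end{lemma}

\begin{proof}
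We may take $U=V$ and $x\ne y$. After eliminating $V\setminus\{x,y\}$ we have $\phi^V_{xy}=w/h'_y$, where $w=W'_{xy}$. By \eqref{E:one}, $h'_y$ has conditional density proportional to $h^{a-1}e^{-h/2-w^2/2h}$. If $w>0$, the substitution $h\mapsto w^2/h$ shows that $(w/h'_y)^{2a}$ has conditional mean one.
\end{proof}

The following facts are special to $a=1/2$. They go back to \cite{STZ,SZ}, and we include the short proofs.

\begin{lemma}\label{L:Half}
Let $a=1/2$. Then $\CZ\equiv1$, and the following hold.
\begin{enumerate}
\item If $w=\sum_jW_{vj}>0$, then $\xi=w/h_v$ satisfies $\E\xi=1$, $\E(\xi-1)^2=1/w$ and $\E(\xi-1)^3=3/w^2$.
\item For $\lambda\ge0$ and $\ell_i=\sqrt{1+\lambda_i}$,
\begin{equation}\label{E:LT}
\E e^{-\langle\lambda,h\rangle/2}=\prod_i\ell_i^{-1}\prod_{\{i,j\}}e^{-W_{ij}(\ell_i\ell_j-1)} .
\end{equation}
Hence the law of $h_A$ depends only on the weights of edges meeting $A$, and the restrictions of $h$ to disjoint sets with no weights between them are independent. In the setting of Lemma \ref{L:t}, $h_\Lambda$ stochastically dominates the field with $\eps=0$.
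\item For a vector $\eta\ge0$, the variable $\langle\eta,G^V\eta\rangle$ has the law of $\|\eta\|_1^2/g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $(2\pi h)^{-1/2}e^{-(h-w)^2/2h}$ is a probability density. Under it, $w/h$ is inverse Gaussian with mean $1$ and shape $w$. So \eqref{E:one} gives $\CZ\equiv1$ by induction, and then gives (1).

Formula \eqref{E:LT} follows from $\CZ\equiv1$ by the substitution $H\mapsto\diag(\ell)H\diag(\ell)$. When $\lambda_\dagger=0$, the pinning contributes the factor $\prod_ie^{-\eps_i(\ell_i-1)}$. This is the Laplace transform of independent nonnegative variables, which gives the domination.

For (3), add a vertex joined to $V$ with weights $\lambda\eta$, where now $\lambda>0$ is a number, and eliminate $V$. Then $\CZ\equiv1$ reads $\E e^{-\lambda^2\langle\eta,G^V\eta\rangle/2}=e^{-\lambda\|\eta\|_1}$. The variable $\|\eta\|_1^2/g$ has the same transform.
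\end{proof}

\section{Upper Bounds by the Flux out of a Box}\label{S:Crit}

In Sections \ref{S:Crit}--\ref{S:Final} we work under $P_W$ as in Lemma \ref{L:t}, with an arbitrary deterministic $\eps\ge0$. We abbreviate $\phi=\phi^\Lambda$. If $a>1$, the couplings are deterministic and at most $\beta$. If $a=1/2$, we allow them to be independent random variables with $\E J_e\le\beta$, and $\E$ includes the average over $J$. Constants $C$ do not depend on $\beta,\Lambda,J$ or $\eps$. Isolated sites are independent of everything else, so we may enlarge $\Lambda$ to contain any given box.

Given $x$, let $B_r=\{j:|j-x|\le r\}$ and $S_r=\{j:|j-x|=r\}$. For $r\ge2$, the \emph{flux} from $x$ to $S_r$ is
\[
\Theta_r=\sum_{u\in S_r}\big(JG^{B_{r-1}\setminus\{x\}}J\big)_{xu}.
\]
Let $\CG_r$ be the $\sigma$-field generated by $h_{\Lambda\setminus B_r}$ and the couplings of edges meeting $\Lambda\setminus B_r$. Put $c_0=\E g^{-1/6}$.

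\begin{lemma}\label{L:Crit}
Suppose that $r\ge\max(2,128c_0)$ and that, for every $x$,
\begin{equation}\label{E:flux}
\E\big[\Theta_r^{1/6}\,\big|\,\CG_r\big]\le r^{-3}.
\end{equation}
Then $\E\phi_{xy}^{1/6}\le2\cdot2^{-|x-y|/r}$ for all $x,y$.
\end{lemma}

\begin{proof}
Let $f(n)$ be the maximum of $\E(\phi^U_{xy})^{1/6}$ over $U\subset\Lambda$ and $|x-y|\ge n$. By Lemma \ref{L:Moment}, $f\le1$. Let $|x-y|\ge n>r$. Cutting a path at its first and last visits to $S_r$ gives
\[
\phi^U_{xy}\le\Theta_r\sum_{u,u'\in S_r}(g_ug_{u'})^{-1/2}\,\phi^{U\setminus B_r}_{u'y}.
\]
Take the power $1/6$ and use its subadditivity. The first and last factors do not depend on $h_{S_r}$. By \eqref{E:g} and Cauchy--Schwarz, averaging over $h_{S_r}$ bounds the middle factor by $c_0$. The last factor is $\CG_r$-measurable, so \eqref{E:flux} yields
\[
f(n)\le(8r)^2c_0r^{-3}f(n-r)\le\tfrac12f(n-r).\qedhere
\]
\end{proof}

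\begin{proposition}\label{P:Flux}
Let $a=1/2$ and $\theta=2$, or let $a>1$ and $\theta>(2a-1)/(a-1)$. Then the hypothesis of Lemma \ref{L:Crit} holds for some $r\le\exp(C(1+\beta)^\theta)$.
\end{proposition}

The next two sections prove this proposition. In its proof we take $x=0$.

\section{Proof of Proposition \ref{P:Flux} for $a>1$}\label{S:Big}

\subsection{A sub-mean value inequality}

Suppose that $H_\Lambda\psi=0$ on the support of a function $\chi$, and that this support lies in $U\subset\Lambda$. Expanding the quadratic form gives
\[
\langle\chi\psi,H_\Lambda\chi\psi\rangle=\CQ(\chi):=\sum_{\{j,j'\}}J_{jj'}\psi_j\psi_{j'}(\chi_j-\chi_{j'})^2 .
\]
By Cauchy--Schwarz for the form $H_U$,
\begin{equation}\label{E:CS}
(\chi_i\psi_i)^2\le G^U_{ii}\,\CQ(\chi).
\end{equation}

\begin{lemma}\label{L:Sub}
For each integer $R\ge1$ there is a probability vector $\pi_R$ on $\{|z|\le R\}$ with the following property. If the set $\{j:|j-i|<R\}$ lies in $U$ and $H_\Lambda\psi=0$ on it, then
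\[
\psi_i^2\le G^U_{ii}\,\frac{C\beta}{\log(1+R)}\sum_j\pi_R(j-i)\psi_j^2 .
\]
\end{lemma}

\begin{proof}
Apply \eqref{E:CS} with $\chi_j=\big(1-\log(1+|j-i|)/\log(1+R)\big)_+$. Since $2\psi_j\psi_{j'}\le\psi_j^2+\psi_{j'}^2$,
\[
\CQ(\chi)\le\frac{C\beta}{\log^2(1+R)}\sum_{|j-i|\le R}\frac{\psi_j^2}{(1+|j-i|)^2}.
\]
Take $\pi_R(z)$ proportional to $(1+|z|)^{-2}$. The normalizing sum is at most $C\log(1+R)$.
\end{proof}

\subsection{A direct argument for $a>2$}

In this range Lemma \ref{L:Sub} can be iterated directly, and this gives the better rate in \eqref{E:theta}.

\begin{lemma}\label{L:Two}
If $a>2$, there is $R\le e^{C(1+\beta)}$ such that $\E\phi_{xy}^2\le2\cdot2^{-|x-y|/R}$.
\end{lemma}

\begin{proof}
The function $\psi_j=\phi_{xj}$ satisfies $H_\Lambda\psi=0$ away from $x$. Let $|i-x|>R$. Fix $(h_j)_{j\ne i}$ and regard $\psi$ as a function of $g=g_i$, which is $h_i$ minus a constant. Every $\psi_j(g)$ is nonincreasing. Moreover $G^{\Lambda\setminus\{x\}}_{ii}=1/(g+c)$ and $\psi_i(g)=c'/(g+c)$, where $c,c'\ge0$ do not depend on $g$. Writing $\E_g$ for the average over $g$, we therefore have
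\[
\E_g\psi_i^2\le(1+\E g^{-2})\,\psi_i(1)^2,\qquad\psi_j(1)^2\le\frac{\E_g\psi_j^2}{P(g\le1)} .
\]
Apply Lemma \ref{L:Sub} at $g=1$, where $G^{\Lambda\setminus\{x\}}_{ii}\le1$. Since $\E g^{-2}<\infty$, we obtain
\[
\E\psi_i^2\le\frac{C\beta}{\log(1+R)}\max_{|j-i|\le R}\E\psi_j^2 .
\]
Choose $R$ so that the prefactor is at most $1/2$, and iterate. The iteration starts from $\E\psi_j^2\le1$, which holds by Lemma \ref{L:Moment}.
\end{proof}

\subsection{The flux for all $a>1$}

Put $q=\theta-1$ and $b=q/(q-1)$, so that $1<b<a$. Let $k_0=\lceil C_1(1+\beta)^\theta\rceil$, where $C_1$ is a large constant, and let $K=2k_0$ and $r=2\cdot4^K$. Define $\psi=1$ on $S_r$ and $\psi=G^{B_{r-1}}J\one_{S_r}$ on $B_{r-1}$. Then $H_\Lambda\psi=0$ on $B_{r-1}$, and $\Theta_r\le4\beta\max_{S_1}\psi$.

For $k\le K$ put $\chi_k(j)=\min\{1,(2-4^{-k}|j|)_+\}$ and $\CQ_k=\CQ(\chi_k)$. Define
\[
A_k=\{4^k\le|j|\le2\cdot4^k\},\qquad A_k^+=\{4^k/2\le|j|\le3\cdot4^k\},\qquad U_k=\{|j|<8\cdot4^k\}.
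\]
The function $\chi_k$ varies only along edges inside $A_k$, so
\begin{equation}\label{E:Qk}
\CQ_k\le2\beta\,16^{-k}\sum_{i\in A_k}\psi_i^2 .
\end{equation}

Fix $k_0\le k<K$. Write $\Gamma_j=G^{U_k}_{jj}$ and $M_k=(16^{-k}\sum_{j\in A_k^+}\Gamma_j^b)^{1/b}$. The function $\chi_{k+1}$ is supported in $U_k$ and equals $1$ on $A_k^+$. So \eqref{E:CS} gives $\psi_j^2\le\Gamma_j\CQ_{k+1}$ on $A_k^+$. Combining this with Lemma \ref{L:Sub} for $R=4^k/2$, we find for $i\in A_k$ that
\[
\psi_i^2\le\Gamma_id_i\CQ_{k+1},\qquad d_i=\min\Big\{1,\frac{C\beta}k\sum_j\pi_R(j-i)\Gamma_j\Big\}.
\]
Now $\sum_{A_k}d_i^q\le\sum_{A_k}d_i\le C(\beta/k)16^kM_k$. H\"older's inequality and \eqref{E:Qk} give
\begin{equation}\label{E:Xk}
\CQ_k\le X_k\CQ_{k+1},\qquad X_k=C\beta(\beta/k)^{1/q}M_k^{1+1/q}.
\end{equation}

The variable $X_k$ is a function of $h_{U_k}$. The set $A_k^+$ lies in $B_r$ and is disjoint from $U_{k-2}$. Since $\Gamma_j\le1/g_j$ and $b<a$, \eqref{E:g} gives $\E[M_k^b\mid h_{U_{k-2}},\CG_r]\le C$. Thus, if $C_1$ is large enough,
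\begin{equation}\label{E:Xsmall}
\E\big[X_k^{1/4}\,\big|\,h_{U_{k-2}},\CG_r\big]\le4^{-24}\qquad(k_0\le k<K).
\end{equation}

It remains to bound the two ends of the chain \eqref{E:Xk}. Let $Y=1+\max_{B_r}g_j^{-1}$, so that $\E[Y\mid\CG_r]\le Cr^2$. The definition of $\psi$ gives $\psi\le C(1+\beta)rY$, which bounds $\CQ_K$ through \eqref{E:Qk}. By \eqref{E:CS}, $\psi_j^2\le Y\CQ_{k_0}$ on $S_1$. Hence
\[
\Theta_r^2\le C(1+\beta)^5r^2Y^3\prod_{k=k_0}^{K-1}X_k .
\]
Take the power $1/12$. Apply H\"older's inequality, with equal exponents, to $Y^{1/4}$, the product over even $k$, and the product over odd $k$. Using \eqref{E:Xsmall} successively in each product, we get
\[
\E\big[\Theta_r^{1/6}\,\big|\,\CG_r\big]\le C(1+\beta)\,r^{1/6}\,r^{1/2}\,4^{-8k_0}=16C(1+\beta)\,r^{-10/3}.
\]
For large $C_1$ this is at most $r^{-3}$, and $r\ge128c_0$. \qed

\section{Proof of Proposition \ref{P:Flux} for $a=1/2$}\label{S:Half}

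For $k\ge1$ let $A_k=\{4^k<|j|<4^{k+1}\}$. Eliminating $A_k$ creates weights between its two boundary layers, of total size
\[
\kappa_k=\sum_{i\in S_{4^k}}\ \sum_{j\in S_{4^{k+1}}}\big(JG^{A_k}J\big)_{ij}.
\]
Comparison with the effective conductance \cite{Pou} gives $\E\kappa_k\le C\beta$. The main step of this section is to gain a factor $1/k$.

\begin{proposition}\label{P:Annulus}
We have $\E\kappa_k\le C(\beta+\beta^2)/k$.
\end{proposition}

We will follow the energy of a test function while the sites of $A_k$ are eliminated one by one. After each step the test function is corrected, in a way that is correlated with the weights just created.

\subsection{One elimination step}

Let $V$ be finite and let $\partial\subset V$. Let $\Omega$ be a real antisymmetric matrix on $V$ with $\Omega_{ij}=0$ whenever $i\in\partial$. For weights $W$, write $\Delta$ for the Laplacian, so that
\[
\langle f,\Delta f\rangle=\CE_W(f):=\sum_{\{i,j\}}W_{ij}(f_i-f_j)^2 .
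\]
For $u:V\to\R$ define
\begin{align*}
\Phi(W,u)&=\sum_{\{i,j\}}W_{ij}(u_j-u_i-\Omega_{ij})^2,\\
\Psi(W)&=\sum_{\{i,i'\}}\sum_{\{j,j'\}}W_{ii'}W_{jj'}(\Omega_{ij}-\Omega_{ij'}-\Omega_{i'j}+\Omega_{i'j'})^2=\tr(\Delta\Omega\Delta\Omega^T).
\end{align*}

Fix $v\notin\partial$ with $w=\sum_jW_{vj}>0$, and put $p_j=W_{vj}/w$. Eliminating $v$ produces the weights $W'_{ij}=W_{ij}+\xi wp_ip_j$, with $\xi$ as in Lemma \ref{L:Half}(1). We regard $W'$ as weights on $V$ which vanish at $v$. Finally, set
\[
F_{ij}=\Omega_{iv}+\Omega_{vj}-\Omega_{ij},\qquad R_v=w\sum_{i,j}p_ip_jF_{ij}^2 .
\]

\begin{lemma}\label{L:Step}
For every $f$ with values in a Euclidean space,
\begin{equation}\label{E:energy}
\E\,\CE_{W'}(f)=\CE_W(f)-w\Big\|\sum_jp_j(f_j-f_v)\Big\|^2 .
\end{equation}
For every $u$ there is a function $u'$, depending on $\xi$ and equal to $u$ on $\partial$, such that
\begin{equation}\label{E:step}
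\E\big[\Phi(W',u')+\Psi(W')\big]\le\Phi(W,u)+\Psi(W)+2R_v .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=p-\one_v$, and define
\[
\Sigma=w\big(\diag(p)-pp^T\big),\qquad\Sigma^*=\Sigma+w\zeta\zeta^T=w\sum_jp_j(\one_j-\one_v)(\one_j-\one_v)^T .
\]
These are the Laplacians of the weights $wp_ip_j$ and of the edges at $v$. The Laplacian of $W'$ is therefore
\begin{equation}\label{E:Delta}
\Delta'=\bar\Delta+(\xi-1)\Sigma,\qquad\bar\Delta=\Delta-w\zeta\zeta^T=\E\Delta'\ge0 .
\end{equation}
This proves \eqref{E:energy}.

\smallskip\noindent\emph{The correction.} Put $\gamma_j=\sum_ip_iF_{ij}$ for $j\in V$. Then $\gamma_v=0$, and $\sum_jp_j\gamma_j=0$ because $F$ is antisymmetric. On $\partial$ the function $\gamma$ takes the constant value $\gamma_\partial=\sum_ip_i\Omega_{iv}$. Define
\[
u'=u-Y(\gamma-\gamma_\partial),\qquad Y=w(\xi-1).
\]
By Lemma \ref{L:Half}(1),
\begin{equation}\label{E:Y}
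\E Y=0,\qquad\E Y^2=w,\qquad\E[\xi(1-Y)]=0,\qquad\E[\xi(1-Y)^2]=w+2 .
\end{equation}

\smallskip\noindent\emph{The change in $\Phi$.} Write $F_{ij}=\gamma_j-\gamma_i+F^\perp_{ij}$. Then $F^\perp$ is antisymmetric and $\sum_ip_iF^\perp_{ij}=0$, so $F^\perp$ is orthogonal to all gradients in $L^2(p\otimes p)$. With $\sigma^2=\frac12\sum_{i,j}p_ip_j(F^\perp_{ij})^2$, this gives
\[
R_v=2w(\Var_p\gamma+\sigma^2).
\]
Let $\omega_{ij}=u_j-u_i-\Omega_{ij}$ and $b_j=\omega_{vj}$, so that $\omega_{ij}=b_j-b_i+F_{ij}$. Separating the old weights from the new ones,
\[
\Phi(W',u')=\sum_{\{i,j\}\not\ni v}W_{ij}\big(\omega_{ij}-Y(\gamma_j-\gamma_i)\big)^2+\xi w\Big(\Var_p\big(b+(1-Y)\gamma\big)+\sigma^2\Big).
\]
The edges at $v$ contribute $w\sum_jp_jb_j^2$ to $\Phi(W,u)$ and $w\Var_p\gamma$ to $\CE_W(\gamma)$. By \eqref{E:Y}, the two terms above thus have means
\[
\Phi(W,u)-w\sum_jp_jb_j^2+w\CE_W(\gamma)-w^2\Var_p\gamma
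\qquad\text{and}\qquad
w\big(\Var_pb+(w+2)\Var_p\gamma+\sigma^2\big).
\]
Adding them and using $\Var_pb\le\sum_jp_jb_j^2$, we obtain
\begin{equation}\label{E:Phi}
\E\Phi(W',u')\le\Phi(W,u)+w\CE_W(\gamma)+R_v .
\end{equation}

\smallskip\noindent\emph{The change in $\Psi$.} The bilinear form $T(A,B)=\tr(A\Omega B\Omega^T)$ is nonnegative on positive semidefinite matrices. By \eqref{E:Delta},
\[
\E\Psi(W')=T(\bar\Delta,\bar\Delta)+w^{-1}T(\Sigma,\Sigma)\le T(\bar\Delta,\Delta)+w^{-1}T(\Sigma^*,\Sigma^*).
\]
Since $\Omega^T\zeta=\gamma_\partial\one-\gamma$, we have $T(\bar\Delta,\Delta)=\Psi(W)-w\CE_W(\gamma)$. Since $(\one_i-\one_v)^T\Omega(\one_j-\one_v)=-F_{ij}$, we have $T(\Sigma^*,\Sigma^*)=wR_v$. Hence
\[
\E\Psi(W')\le\Psi(W)-w\CE_W(\gamma)+R_v .
\]
Adding this to \eqref{E:Phi} cancels the term $w\CE_W(\gamma)$ and proves \eqref{E:step}.
\end{proof}

\subsection{Proof of Proposition \ref{P:Annulus}}

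Put $L=4^k$. The variable $\kappa_k$ is decreasing in $h_{A_k}$. By Lemma \ref{L:Half}(2), we may therefore remove the pinning and take $V=A_k\cup\partial$, where $\partial=S_L\cup S_{4L}$.

\smallskip\noindent\emph{The kernel.} Let $f_j=\min\{1,(|j|/L-2)_+\}$. Fix a smooth even function $\chi:\R^2\to[0,1]$ with $\chi(z)=1$ for $|z|\le1/2$ and $\chi(z)=0$ for $|z|\ge1$. Define
\[
\Omega^\rho_{ij}=(f_j-f_i)\,\chi\Big(\frac{j-i}\rho\Big),\qquad\Omega=\frac1{2k}\sum_{\rho=2,4,8,\dots,L}\Omega^\rho .
\]
The sum has $2k$ terms. The matrix $\Omega$ is antisymmetric. It vanishes for $i\in\partial$, because $f$ is constant within distance $L$ of each boundary layer. For nearest neighbors, $\Omega_{ij}=f_j-f_i$, so $\Phi(J,f)=0$.

Eliminate the sites of $A_k$ one at a time in a fixed order. Start from $u=f$ and update $u$ by Lemma \ref{L:Step}; a site with $w=0$ is simply deleted, with $R_v=0$. By Lemma \ref{L:Elim}, Lemma \ref{L:Step} applies at each step conditionally on $J$ and on the previous steps. At the end only $\partial$ remains. There $\Omega=0$, while $u=0$ on $S_L$ and $u=1$ on $S_{4L}$, so $\Phi=\kappa_k$. Consequently
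\begin{equation}\label{E:total}
\E\kappa_k\le\E\Psi(J)+2\,\E\sum_{v\in A_k}R_v ,
\end{equation}
where $R_v$ is computed with the weights present when $v$ is eliminated.

\smallskip\noindent\emph{The first term.} Consider lattice edges $\{i,i'\}$ and $\{j,j'\}$, and the double difference $\Omega^\rho_{ij}-\Omega^\rho_{ij'}-\Omega^\rho_{i'j}+\Omega^\rho_{i'j'}$. The double difference of $f_j-f_i$ is zero. So that of $\Omega^\rho$ vanishes unless $\rho/2-2<|i-j|<\rho+2$. By the product rule it is at most $C/(L\rho)$ in absolute value, since $f$ is $1/L$-Lipschitz.

Thus each pair of edges sees a bounded number of scales $\rho$, and each scale is seen by at most $CL^2\rho^2$ pairs. Equal edges contribute zero by antisymmetry, and distinct edges have independent couplings. Therefore
\begin{equation}\label{E:Psi0}
\E\Psi(J)\le\frac{C\beta^2}{k^2}\sum_\rho\frac{L^2\rho^2}{(L\rho)^2}\le\frac{C\beta^2}k .
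\end{equation}

\smallskip\noindent\emph{The second term.} Fix $v$ and $i,j\ne v$. Put $d=\min(|i-v|,L)$ and $d'=\min(|j-v|,L)$, and assume by symmetry that $d\le d'$. The quantity $\Omega^\rho_{iv}+\Omega^\rho_{vj}-\Omega^\rho_{ij}$ vanishes if $\rho\ge4d'$, because all three cutoffs then equal $1$. It is always at most $C\min(\rho,d)/L$ in absolute value, because $\Omega^\rho$ is bounded by $\rho/L$ and is $C/L$-Lipschitz in each argument. Summing over $\rho$,
\[
F_{ij}^2\le\frac{C}{k^2L^2}\,d^2\Big(1+\log\frac{d'}d\Big)^2\le\frac C{k^2L^2}\,dd'\sqrt{d/d'} .
\]
For $\rho\in\{1,2,4,\dots,L\}$ let $p(\rho)=\sum_{|j-v|\ge\rho}p_j$. Grouping $d$ and $d'$ dyadically gives
\begin{equation}\label{E:Rv}
R_v\le\frac{Cw}{k^2L^2}\sum_{\rho\le\rho'}\sqrt{\rho/\rho'}\;\rho\,p(\rho)\,\rho'p(\rho')\le\frac C{k^2L^2}\sum_\rho\rho^2\,w\,p(\rho)^2 .
\end{equation}

Now fix $\rho$. The Gaussian kernel is positive definite, so there are unit vectors $n_j$ with $\langle n_i,n_j\rangle=\exp(-\|i-j\|_2^2/\rho^2)$. Taking the component along $n_v$ shows that
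\[
\Big\|\sum_jp_j(n_j-n_v)\Big\|\ge\sum_jp_j\big(1-\langle n_j,n_v\rangle\big)\ge\tfrac12p(\rho).
\]
Summing \eqref{E:energy} over all the steps therefore gives
\[
\E\sum_{v\in A_k}w\,p(\rho)^2\le4\,\E\,\CE_J(n)\le C\beta L^2/\rho^2 .
\]
There are $2k+1$ scales in \eqref{E:Rv}, so $\E\sum_vR_v\le C\beta/k$. Together with \eqref{E:total} and \eqref{E:Psi0}, this proves the proposition. \qed

\subsection{From annuli to the flux}

Let $k_0=\lceil C_1(1+\beta)^2\rceil$, $K=2k_0$ and $r=4^K$. By Proposition \ref{P:Annulus} we can choose $C_1$ so that $c_0(\E\kappa_k)^{1/6}\le4^{-8}$ for all $k\ge k_0$.

Put $T_{k_0}=B_{4^{k_0}}\setminus\{0\}$, and $T_k=S_{4^k}$ for $k>k_0$. First eliminate all the annuli $A_k$ with $k_0\le k<K$. Then eliminate $T_{k_0},\dots,T_{K-1}$ in this order.

Consider the weights $W'$ present just before $T_k$ is eliminated. Let $\eta_k$ be the vector of weights from $0$ to $T_k$, and let $\zeta_k(i)=\sum_{j\in T_{k+1}}W'_{ij}$ for $i\in T_k$. Since $T_k$ separates $T_{k+1}$ from the earlier layers and annuli, $\|\zeta_k\|_1=\kappa_k$, and there is no weight yet from $0$ to $T_{k+1}$. With $G'=(H')^{-1}$ it follows that
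\[
\|\eta_{k+1}\|_1\le\langle\eta_k,G'\zeta_k\rangle\le\langle\eta_k,G'\eta_k\rangle^{1/2}\langle\zeta_k,G'\zeta_k\rangle^{1/2}.
\]
By Lemma \ref{L:Elim}, Lemma \ref{L:Half}(3) and Cauchy--Schwarz, the conditional mean of $\|\eta_{k+1}\|_1^{1/6}$ is at most $c_0\|\eta_k\|_1^{1/6}\kappa_k^{1/6}$. Also $\|\eta_{k_0}\|_1=\sum_jJ_{0j}$ and $\|\eta_K\|_1=\Theta_r$.

The variable $\kappa_k$ depends only on $h_{A_k}$ and the couplings of edges meeting $A_k$. By Lemma \ref{L:Half}(2), the $\kappa_k$ are independent of each other and of $\sum_jJ_{0j}$. For the same reason, $\Theta_r$ is independent of $\CG_r$. Hence
\[
\E\big[\Theta_r^{1/6}\,\big|\,\CG_r\big]\le(4\beta)^{1/6}\prod_{k=k_0}^{K-1}c_0(\E\kappa_k)^{1/6}\le(4\beta)^{1/6}r^{-4}.
\]
For large $C_1$ this is at most $r^{-3}$, and $r\ge128c_0$. \qed

\section{Bounds on Correlations: Proofs of Theorems \ref{T:Laplace} and \ref{T:Green}}\label{S:Final}

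Lemma \ref{L:Crit} and Proposition \ref{P:Flux} give exponential decay of $\E\phi_{xy}^{1/6}$. For $a>2$ we use Lemma \ref{L:Two} instead. Interpolating with Lemma \ref{L:Moment} by H\"older's inequality, we obtain for every $0<p<2a$ that
\begin{equation}\label{E:main}
\E\phi_{xy}^p\le2e^{-m|x-y|},\qquad1/m\le\exp\big(C'(1+\beta)^\theta\big),
\end{equation}
with $\theta$ as in \eqref{E:theta}.

\begin{proof}[Proof of Theorem \ref{T:Laplace}]
If $\eps$ is supported at $0$, Lemma \ref{L:t} gives $e^{t_v-t_0}=G_{0v}/G_{00}=\phi_{0v}$. Apply \eqref{E:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Green}]
We have $G_{xy}\le\phi_{xy}/g_x$, and $g_x$ is independent of $\phi_{xy}$ by \eqref{E:g}. So the first bound follows from \eqref{E:main}.

Now let $a=1/2$. Since $e^t=G\eps$, both $\eps_xG_{xy}$ and $\eps_yG_{yy}$ are at most $e^{t_y}$. Hence
\[
G_{xy}=(G_{xy}G_{yy})^{1/2}\phi_{yx}^{1/2}\le(\eps_x\eps_y)^{-1/2}e^{t_y}\phi_{yx}^{1/2}.
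\]
The variable $\phi_{yx}$ is a function of $h_{\Lambda\setminus\{y\}}$. After $\Lambda\setminus\{y\}$ is eliminated, $e^{t_y}=W'_{y\dagger}/h'_y$, which has conditional mean one by Lemma \ref{L:Half}(1). Apply \eqref{E:main} with $p=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Prob}]
By the magic formula of \cite{BCHS}, the arboreal gas on a finite connected graph connects $x$ to $y$ with probability $\langle e^{t_y-t_x}\rangle$, computed with $a=3/2$ and pinning at $x$. So (1) is Theorem \ref{T:Laplace} with $p=1$.

For (2) we use two results of \cite{ST}. On a finite connected graph, the jump chain of the VRJP with weights $J$, started at $0$, is the random walk in the random conductances $c_{ij}=J_{ij}e^{t_i+t_j-2t_0}$, where $t$ has law $\mu$ with $a=1/2$ and pinning at $0$. The ERRW with initial weights $\alpha_e$ is the same chain with independent $J_e\sim\mathrm{Gamma}(\alpha_e,1)$. In both cases $\E J_e\le\beta$. By H\"older's inequality and \eqref{E:main},
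\[
\E c_{ij}^{1/4}\le\beta^{1/4}\big(\E\phi_{0i}^{3/4}\;\E\phi_{0j}^{3/4}\big)^{1/3}\le C_\beta\,e^{-m|i|/3},
\]
uniformly in $\Lambda$.

Let $\Lambda$ run through boxes exhausting $\Z^2$. For neighbors $i,j$ we have $e^{t_j-t_i}\le h_i/J_{ij}$, and the law of $(h_i,J_{ij})$ does not depend on $\Lambda$ once $\Lambda$ is large. So each $\log c_{ij}$ is tight. Any subsequential limit is a law on positive conductances. It represents the walk on $\Z^2$, because the law of the first $n$ steps does not depend on $\Lambda$ once $\Lambda$ is large. By Fatou's lemma, $\sum_ec_e^{1/4}<\infty$ almost surely in the limit. Hence $\sum_ec_e<\infty$, which is positive recurrence.
\end{proof}

\section{Positivity of the Coefficients: Proof of Theorem \ref{T:Pos}}\label{S:Pos}

Let $a=n+1/2$. Lemma \ref{L:t} holds on any finite graph, so it suffices to study $\CZ(W)$ for general weights. Now $\CZ(W)$ is the mean of $(\det H)^n$ under the measure with $a=1/2$. By \eqref{E:LT}, it is a polynomial in $W$.

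For $l\in\Z$ put $I_l(w)=(2\pi)^{-1/2}\int_0^\infty h^{l-1/2}e^{-(h-w)^2/2h}\,dh$. The classical formula for Bessel functions of half-integer order, and the substitution $h\mapsto w^2/h$, give for $l\ge0$
\begin{equation}\label{E:I}
I_l(w)=\sum_{j=0}^l\frac{(l+j)!}{2^jj!\,(l-j)!}\,w^{l-j},\qquad I_{-l-1}(w)=w^{-2l-1}I_l(w).
\end{equation}
In particular, $I_l(w)=O(w^l)$ as $w\to\infty$ for every $l\in\Z$.

We show by induction on $|V|$ that $\CZ$ has nonnegative coefficients and total degree at most $n(|V|-1)$. For $|V|=1$ it is the constant $I_n(0)$. Let $|V|\ge2$ and $v\in V$. In \eqref{E:one}, expand $\CZ(W')=\sum_{m\ge0}h^{-m}P_m(W)$ to get
\begin{equation}\label{E:rec}
\CZ(W)=\sum_{m\ge0}I_{n-m}(w)P_m(W),\qquad w=\sum_jW_{vj}.
\end{equation}
By the induction hypothesis, $P_m$ has nonnegative coefficients and total degree at most $n(|V|-2)+m$. It is homogeneous of degree $2m$ in the weights at $v$. Scaling all the weights by $\lambda\to\infty$ in \eqref{E:rec} proves the bound on the total degree of $\CZ$.

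Now consider a monomial of $\CZ$. Its degrees in the weights at the various vertices add up to at most $2n(|V|-1)$. So there is a vertex $v$ at which its degree is at most $2n$, and we use \eqref{E:rec} with this $v$. Scale the weights at $v$ by $\lambda\downarrow0$. By \eqref{E:I}, each term with $m>n$ is
\[
O\big(\lambda^{1-2(m-n)}\lambda^{2m}\big)=O(\lambda^{2n+1}).
\]
Hence the polynomial $\CZ-\sum_{m\le n}I_{n-m}(w)P_m$ contains no monomial of degree at most $2n$ in the weights at $v$. Our monomial thus has the same coefficient in $\CZ$ as in $\sum_{m\le n}I_{n-m}(w)P_m$. That coefficient is nonnegative by \eqref{E:I}, which completes the induction.

Finally, fix an edge $e$. If $V$ consists of its two endpoints, then $\CZ=I_n(0)I_n(W_e)$. Applying \eqref{E:rec} at vertices outside $e$ shows inductively that $\CZ$ has degree at most $n$ in $W_e$. Setting all other weights to zero leaves $I_n(0)^{|V|-1}I_n(W_e)$, in which $W_e^k$ has a positive coefficient for each $k\le n$. Since all coefficients of $\CZ$ are nonnegative, $\partial^k_{W_e}\CZ>0$ for all $W\ge0$. \qed

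\end{document}
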